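# Constant slowdown in two-dimensional arrays with linearly many worst-case faults

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how much an $N\times N$ array of processors is slowed down when an adversary destroys some of its nodes. The surviving nodes have to emulate the intact array. They may duplicate computations and exchange messages, but they cannot move the state of a processor. Cole, Maggs and Sitaraman showed in 1993 that for fixed $\varepsilon>0$, any $N^{1-\varepsilon}$ faults cost only a constant factor in time. We remove the $\varepsilon$. For any set of $f<N^2$ faults, $T$ steps of the intact array can be emulated in time $O((1+f^2/N^2)(T+N))$, and for $T\ge 5N$ this is optimal for every $f$. In particular, the worst-case slowdown is bounded if and only if $f=O(N)$. The proof is a multi-scale construction whose load, congestion and delay do not grow with the number of scales. It also applies to clustered faults that cover a constant fraction of the array.

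## 1 Introduction

Emulation measures what a damaged network can still do. If the surviving processors can imitate the intact network step by step, losing a factor $S$ in time, then every algorithm for that network survives with the same loss. The factor $S$ is called the *slowdown*. We consider the $N\times N$ array with $f$ faulty nodes placed by an adversary. A faulty node can neither compute nor forward messages. We prove that the optimal slowdown has two regimes:

1. it is *bounded* as long as $f=O(N)$;
2. it is *quadratic*, of order $(f/N)^2$, when $N\le f<N^2$.

The lower bound is the standard observation that $f$ faults can cut the array into pieces of side $O(N^2/f)$. Our contribution is the upper bound, which says that no arrangement of faults is substantially worse. See Table 1.

| Number of faults | Previous upper bound | Optimal slowdown |
|---|---|---|
| $f\le N^{1-\varepsilon}$ | $O_\varepsilon(1)$ | $\Theta(1)$, uniformly in $\varepsilon$ |
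| $f\le N$ | $O_\varepsilon(N^\varepsilon)$ | $\Theta(1)$ |
| $N\le f<N^2$ | $O_\varepsilon(N^\varepsilon f^2/N^2)$ | $\Theta(f^2/N^2)$ |

*Table 1. Worst-case slowdown. The first previous bound is the theorem of [3, 4]. The other two come from applying it to a subarray.*

**Fault tolerance in arrays and other networks.** Early work embedded the intact array into the faulty one, so that each processor is imitated by exactly one survivor [5, 6, 8]. Such embeddings achieve constant slowdown only against a bounded number of worst-case faults; see the discussion in [4, 9]. For the particular tasks of routing and sorting, Kaklamanis et al. [6] showed that order $N$ faults can be tolerated.

Redundant emulations, studied systematically by Koch et al. [7], let several survivors imitate the same processor. Leighton, Maggs and Sitaraman [9] used them to show that $n$-node butterflies and shuffle-exchange networks tolerate $n^{1-\varepsilon}$ faults. Cole, Maggs and Sitaraman [3, 4] proved that the $N\times N$ array tolerates $N^{1-\varepsilon}$ faults. To our knowledge this has remained the best result for arrays, leaving the range between $N^{1-\varepsilon}$ and $N$ open.

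**Motivation for the model.** The state of a processor may be much larger than a message, so we follow [4] and do not allow states to travel. If they could, long links could be hidden by letting the computation drift through the network, as in [2]. Without this freedom, nested fault patterns are a real obstruction. A one-dimensional array, even one whose faulty nodes still forward messages, tolerates only polylogarithmically many faults [4].

### 1.1 Main methodological contributions

We use the basic repair step of [3, 4]. A damaged square is emulated together with a margin around it, so that the margin is computed twice. Information needs many steps to cross the margin, and this time pays for the long wires to the replacement. The replacement lies on hardware with faults of its own, so the step must be repeated. With order $N$ faults the number of scales is unbounded, and we cannot afford to lose a constant at each scale. There are three places where such a loss could occur.

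*Space.* A replacement is larger than what it replaces. We therefore place processors sparsely in all rows and columns that pass near a damaged square. The square is then responsible for so few processors that their replacement, margin included, fits into a small and much cleaner part of the square itself. Contracting a few strips in each coordinate is a device familiar from the construction of Lipschitz maps in the plane [1].

*Time.* The centre of a replacement has to run ahead of its rim. We describe this by time offsets, as in the retiming of circuits [10]. We let the offsets vary only on rows and columns that stay away from the next generation of damage. Their slopes then do not add up over generations.

*Wires.* Wires of many scales compete for the same nodes. We select the damaged squares by a Calderón–Zygmund stopping rule, which gives a packing condition of Carleson type (see [11] for these notions). We gather wires along dyadic boundaries in the manner of a Whitney decomposition, and keep them off the lines that meet many smaller repairs.

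### 1.2 Emulation model

**Definition 1.1 (Guest and host).** Let $G_N$ be the nearest-neighbour graph on $\{0,\dots,N-1\}^2$. In the *guest* $G_N$, each node has a state. In step $t=1,2,\dots$ the node updates its state and emits one message to its neighbours. The outcome depends on its previous state and, for $t\ge2$, on the messages that its neighbours emitted in step $t-1$. The *host* is the graph $G_N-F$, where $F$ is a fixed and known set of *faults*. Its nodes are called *live*.

Different messages for different neighbours can be concatenated at the cost of a constant factor. A faulty edge can be treated by declaring one endpoint faulty.

**Definition 1.2 (Static emulation).** We place *copies* of guest nodes on live nodes. Each copy starts in the initial state of its guest node and never moves. In one host step, a live node may execute the next step of one of its copies, provided that it holds the messages needed for this. It may also send one message along each incident edge. Messages may be duplicated and stored. The host has *emulated $T$ steps* once every guest node has a copy that has executed $T$ steps.

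### 1.3 Results

**Theorem 1.3 (Upper bound).** *There is an absolute constant $C$ such that for every $N$, every set of $f<N^2$ faults and every $T$, the host can emulate $T$ steps of $G_N$ in at most*
$$C\Big(1+\frac{f^2}{N^2}\Big)(T+N)$$
*host steps. The placement of the copies depends only on $N$ and the faults.*

**Theorem 1.4 (Lower bound).** *For every $N$ and $f<N^2$ there is a set of at most $f$ faults for which emulating $T\ge5N$ steps takes at least $\frac1{10}(1+f^2/N^2)(T+N)$ host steps.*

**Corollary 1.5.** *The array $G_N$ tolerates $f(N)$ worst-case faults with constant slowdown if and only if $f(N)=O(N)$.*

#### 1.3.1 Extensions and limitations

The construction depends on the total diameter of the damage rather than on the number of faults. The next theorem therefore allows order $N^2$ faults if they are clustered.

**Theorem 1.6 (Clustered faults).** *There are absolute constants $c,C>0$ such that the following holds. If the faults can be covered by axis-parallel squares of total side length at most $cN$, then $T$ steps of $G_N$ can be emulated in $C(T+N)$ host steps.*

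We do not optimise constants, and we do not bound the storage used for messages that arrive early. Our construction uses the fact that $cN$ faults miss most rows and columns. It does not decide whether the $d$-dimensional array tolerates order $N^{d-1}$ faults for $d\ge3$.

### 1.4 Proof outline and organisation of the paper

Section 2 contains the lower bound. In Section 3.1 we reduce the upper bound to finding a *layout*, a geometric object that makes no reference to $T$. In Section 3.2 we build a tree of nested replacements, called *modules*. In Section 3.3 we decide which copy supplies messages to which, and show that a message passing a repair of size $\rho$ may take time of order $\rho$. In Sections 3.4 and 3.5 we construct wires of that length with bounded overlap. Section 3.6 completes the proofs.

### 1.5 Notation

The side length $\ell(R)$ of a square $R\subset\mathbb Z^2$ is its number of rows, and $\ell(\emptyset)=0$. A *dyadic square* has the form $2^k(z+[0,1)^2)\cap\mathbb Z^2$ with $k\ge0$ and $z\in\mathbb Z^2$. For $k\ge1$ it is the *parent* of four *children*. Two dyadic squares are nested or disjoint. They are *adjacent* if they have the same size and lie side by side. For odd $j$, the square $jR$ is concentric with $R$ and has side length $j\ell(R)$.

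A *line* of $R$ is a row or column of $R$. For a direction $\nu\in\{\pm e_1,\pm e_2\}$, the *$\nu$-side* of $R$ is its outermost line in direction $\nu$. We fix
$$M:=2^{14},\qquad \delta:=M^{-2},\qquad K:=200M.$$
A *tile* is a dyadic square of side $M$. In the proofs, all implied constants are absolute.

## 2 Lower Bound

*Proof of Theorem 1.4.* Let $j=\lfloor f/(2N)\rfloor$. Destroy $j$ rows and $j$ columns, spaced as evenly as possible. Every component of the host then has at most $N^2/(j+1)^2$ nodes.

If a component executes step $t\ge2$ of a guest node, it must also execute step $t-1$ of each neighbour, because messages cannot enter it from outside. The guest has diameter less than $2N$. Hence a component that executes step $T$ of some guest node executes the first $T-2N$ steps of all guest nodes. This takes at least $(j+1)^2(T-2N)$ host steps. Finally,
$$(j+1)^2\ge\max\Big\{1,\frac{f^2}{4N^2}\Big\}\ge\frac15\Big(1+\frac{f^2}{N^2}\Big),$$
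and $T-2N\ge(T+N)/2$ for $T\ge5N$. ∎

## 3 Upper Bound

### 3.1 From layouts to emulations

**Definition 3.1 (Layout).** Let $C$ be a positive integer. A *$C$-layout* of $G_n$ in the host consists of copies of the nodes of $G_n$, together with the following data.

- Each copy $c$ has an integer *offset* $\theta(c)$ with $|\theta(c)|\le Cn$.
- Each copy of a guest node $v$ has, for each neighbour $u$ of $v$, a *supplier*, which is a copy of $u$.
- Each copy $c$ has a *net* $\mathcal N(c)$. This is a connected subgraph of the host that contains $c$ and all copies supplied by $c$.

We require:

- **(L1)** every guest node has a copy, and every host node carries at most one copy;
- **(L2)** every host node lies in at most $C$ nets;
- **(L3)** if $c'$ supplies $c$, then their distance in $\mathcal N(c')$ is at most $\theta(c)-\theta(c')+C$.

**Lemma 3.2.** *Given a $C$-layout of $G_n$, the host can emulate $T$ steps of $G_n$ in $O(C^2(T+n))$ steps.*

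*Proof.* Fix a breadth-first tree in each net, rooted at its copy. Group the host steps into rounds of $C+1$ steps. Copy $c$ executes its step $t$ in the first host step of round $Ct+\theta(c)+Cn$.

In the other $C$ steps of each round, every message advances by one edge along all branches of its tree. The messages of a net start in different rounds, so each net uses a given edge at most once per round. By (L2), $C$ steps suffice.

A message emitted in round $s$ is available at distance $d$ at the start of round $s+d$. By (L3), the message from step $t$ of a supplier therefore reaches $c$ before $c$ executes step $t+1$. ∎

For the rest of the section, let $F_1,F_2,\dots$ be disjoint dyadic squares that cover the faults. Define the *weight* of a dyadic square by
$$w(R):=\sum_i\ell(F_i\cap R).$$
For Theorem 1.3 the $F_i$ will be single nodes, so that $w$ counts faults. In general $w$ is monotone and integer-valued, and at most $w(R)$ rows and at most $w(R)$ columns of $R$ contain a fault. Our goal is the following statement.

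**Proposition 3.3.** *There is an absolute constant $C$ with the following property. If $P\subseteq\{0,\dots,N-1\}^2$ is a dyadic square with*
$$\ell(P)=4m\ge8M\qquad\text{and}\qquad w(P)\le\delta m/100,\tag{3.1}$$
*then $G_{m/2}$ has a $C$-layout in the host.*

### 3.2 Zones and modules

Call a dyadic square $R$ *heavy* if $w(R)>\delta\ell(R)$, and *clean* if $w(R)\le2\delta\ell(R)$. A square may be both. A clean square is contained in no $F_i$, so its weight equals $\sum_{F_i\subsetneq R}\ell(F_i)$. This has two consequences. The weight of a clean square is the sum of the weights of its children. Also, disjoint clean subsquares of a dyadic square $R$ have total weight at most $w(R)$.

**Definition 3.4 (Module).** A *module* of *scale* $m$ consists of a dyadic square $P$ satisfying (3.1) and a set of *cells*. The lower left $3m\times3m$ part of $P$ is the *frame*. It consists of nine dyadic squares of side $m$, and the cells are some of these, always including the central one.

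The *zones* of the module are the maximal heavy dyadic squares contained in its cells. Its *blocks* are the dyadic squares of side at least $M$ that lie in a cell and are not strictly contained in a zone.

**Lemma 3.5.** *The zones of a module are disjoint and cover the faults in its cells. They satisfy*
$$\ell(Q)\ge M^2/2\quad\text{for each zone }Q,\qquad\sum_Q\ell(Q)\le m/100.\tag{3.2}$$
*Every zone is a block, and every block is clean. A dyadic square that contains a block and lies in a cell is a block.*

*Proof.* A faulty node is a heavy square, so it lies in a zone. By (3.1) no cell is heavy. Hence the parent of a zone $Q$ lies in a cell and is not heavy, which gives $1\le w(Q)\le2\delta\ell(Q)$. So $Q$ is clean and $\ell(Q)\ge M^2/2$. Moreover,
$$\sum_Q\ell(Q)\le\delta^{-1}\sum_Qw(Q)\le w(P)/\delta\le m/100.$$
A block that is not a zone is not heavy, so it is clean. The remaining claims follow from the definitions. ∎

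Next we choose where the processors of a module sit. Call a line of the frame *marked* if it meets $3Q$ for some zone $Q$ of the module. By (3.2), at most $3m/100$ columns are marked. The frame consists of three vertical strips of width $m$. In each strip, select the first and the last column of every tile. Then select further unmarked columns until exactly $m/2$ columns of the strip are selected. Select rows in the same way.

The *sites* of the module are the points of its cells that lie on a selected row and a selected column. They have two properties.

- Every cell contains an $(m/2)\times(m/2)$ grid of sites.
- A block of side $r$ inside $3Q$, for a zone $Q$, contains only a $(2r/M)\times(2r/M)$ grid of sites.

The outermost lines of every block are selected. For a site $a$ and a direction $\nu$, let $a\oplus\nu$ be the next crossing of selected lines in direction $\nu$, if this point exists and is a site. Otherwise $a\oplus\nu$ is undefined, and then $a$ lies on the $\nu$-side of its cell. The *rim* is the set of sites on the outermost lines of the frame.

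**Lemma 3.6 (Height function).** *On the sites of a module of scale $m$ there is an integer function $\psi$ with $|\psi|\le m$ such that*

1. *$\psi=-m$ on the central cell, and $\psi=m$ on the rim;*
2. *$|\psi(a\oplus\nu)-\psi(a)|\le8$ whenever $a\oplus\nu$ is defined;*
3. *$\psi$ is constant on the sites in $3Q$, for every zone $Q$.*

*Proof.* Put $h_1=0$ on the selected columns of the middle strip. For a selected column $x$ in an outer strip, count the unmarked selected columns of that strip between the middle strip and $x$, including $x$. Let $h_1(x)$ be the minimum of this count and $m/4$.

Then $h_1$ changes by at most $1$ between consecutive selected columns, and it is constant along every interval of marked columns. It equals $m/4$ on the two outermost columns, since $m/2-3m/100\ge m/4$. Define $h_2$ on the rows in the same way, and set $\psi=8\max\{h_1,h_2\}-m$. ∎

**The replacement of a zone.** Let $Q$ be a zone of side $r$ in a module $\mathcal M$. Starting from $Q$, pass ten times to a child of least weight. Each step divides the weight by at least four, so all squares on the way are clean. The last one, $P_Q$, has side $4m_Q$, where
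$$m_Q=4r/M\ge2M,\qquad w(P_Q)\le4^{-10}\cdot2\delta r=\delta m_Q/128.\tag{3.3}$$
Thus $P_Q$ satisfies (3.1).

Match the nine squares of its frame with the nine dyadic squares of side $r$ in $3Q$, according to position. Take as cells the partners of those blocks of $\mathcal M$ that can be reached from $Q$ by steps between adjacent blocks inside $3Q$. Each such block can be reached in at most two steps. This defines a module $\mathcal M_Q$, whose central cell is the partner of $Q$.

A cell of $\mathcal M_Q$ and its partner contain grids of sites of the same size, since $m_Q/2=2r/M$. For a site $a$ of $\mathcal M_Q$, let $a^\uparrow$ be the site of $\mathcal M$ in the same grid position. We have $(a\oplus\nu)^\uparrow=a^\uparrow\oplus\nu$ whenever the left side is defined. Also, $a$ lies on the $\nu$-side of its cell exactly when $a^\uparrow$ lies on the $\nu$-side of the partner block.

We start with the *root module*, given by the square $P$ of Proposition 3.3 with only its central cell. We then replace every zone of every module recursively. By (3.2) and (3.3), the scale drops by a factor of at least $3$ in each generation, so we obtain a finite tree of modules. The zones of all modules form a forest, in which one zone contains another exactly when it is its ancestor. A dyadic square is a block of at most one module.

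### 3.3 Copies, suppliers and offsets

Identify the sites of the root module with the nodes of $G_{m/2}$. In every other module, let the site $a$ stand for the same guest node as $a^\uparrow$. We place a copy on each site that lies in no zone of its own module, and we identify the copy with that site. Its tile is a block and contains no fault.

Every site $a$ has a *representative* $\operatorname{rep}(a)$, which is a copy of the same guest node. If $a$ is a copy, then $\operatorname{rep}(a)=a$. If $a$ lies in a zone $Q$, then $a=\hat a^\uparrow$ for a site $\hat a$ in the central cell of $\mathcal M_Q$, and we set $\operatorname{rep}(a)=\operatorname{rep}(\hat a)$.

In particular, every guest node has a copy. The copies of a module lie outside its zones, while its descendants lie inside them. Hence (L1) holds.

Now let $a_0$ be a site whose guest node has a neighbour in direction $\nu$. Put $a_{i+1}=a_i^\uparrow$, and let $j\ge0$ be the first index for which $b:=a_j\oplus\nu$ is defined. This happens at the latest in the root module. Set
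$$\operatorname{sup}(a_0,\nu):=\operatorname{rep}(b).$$
This is a copy of the required neighbour, and it equals $\operatorname{sup}(a_i,\nu)$ for all $i\le j$.

If $a_0$ is a copy, we take $\operatorname{sup}(a_0,\nu)$ as its supplier and call $(a_0,\nu)$ a *request*. A request involves up to two zones of the module $\mathcal M$ to which $a_j$ and $b$ belong.

- If $j\ge1$, let $Q$ be the zone for which $a_{j-1}$ is a site of $\mathcal M_Q$, and let $r=\ell(Q)$. If $j=0$, let $r=0$.
- If $b$ lies in a zone $Q'$ of $\mathcal M$, let $r'=\ell(Q')$. Otherwise let $r'=0$.

The *size* of the request is $\rho:=\max\{r,r'\}$.

**Lemma 3.7 (Geometry of a request).** *Suppose that $\rho>0$, and let $A\ni a_j$ and $B\ni b$ be the dyadic squares of side $\rho$. Then $A$ and $B$ are adjacent blocks of $\mathcal M$. The site $a_j$ lies on the $\nu$-side of $A$, and $b$ lies on the $(-\nu)$-side of $B$. If $r\ge r'$, then $A,B\subset5Q$ and $a_{j-1}$ lies on the rim of $\mathcal M_Q$. If $r<r'$, then $A,B\subset3Q'$.*

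*Proof.* If $j=0$, let $R$ be the tile of $a_0$. Otherwise let $R$ be the partner of the cell of $a_{j-1}$. In both cases $R$ is a block of $\mathcal M$ containing $a_j$.

Suppose that $r\ge r'$, so that $j\ge1$ and $A=R$. Since $a_{j-1}\oplus\nu$ is undefined, $a_j$ lies on the $\nu$-side of $A$. So $B$ is adjacent to $A$, and it is not the partner of a cell of $\mathcal M_Q$. The square $B$ contains the site $b$, so it lies in a cell of $\mathcal M$. As $r'\le r$, it is a block. If it were inside $3Q$, it could be reached from $Q$ through $A$ and would be the partner of a cell. Hence $B\subset5Q\setminus3Q$, and $a_{j-1}$ lies on the rim.

Suppose that $r<r'$, so that $B=Q'$. The block $R$ is smaller than the zone $Q'$, so it is not contained in it. Therefore $A\supset R$ is a block different from $B$. The outermost lines of $A$ and $B$ are selected and $b=a_j\oplus\nu$. Hence the two blocks are adjacent and the two sites lie on their facing sides. ∎

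Define $\phi=\psi$ on the root module. On every other module put
$$\phi(a):=\phi(a^\uparrow)+\psi(a),$$
where $\psi$ is the height function of the module of $a$. By Lemma 3.6(3) and induction, $\phi-\psi$ is constant on each module. This is why slopes do not accumulate: in every module,
$$|\phi(a\oplus\nu)-\phi(a)|\le8.\tag{3.4}$$
Since the scales decrease geometrically, $|\phi|\le2m$ everywhere, where $m$ is the scale of the root.

**Lemma 3.8 (Time available to a request).** *Every request $(a_0,\nu)$ of size $\rho$ satisfies*
$$\phi(a_0)-\phi(\operatorname{sup}(a_0,\nu))\ge\rho/M-8.$$

*Proof.* On the way from $b$ to $\operatorname{rep}(b)$ we only visit central cells. By Lemma 3.6(1) and (3.3),
$$\phi(\operatorname{rep}(b))\le\phi(b)-4r'/M.\tag{3.5}$$
On the other side, $\phi(a_0)=\phi(a_j)+\sum_{i<j}\psi(a_i)$. If $j\ge1$, then $|\psi(a_{j-1})|\le4r/M$. The earlier terms have total absolute value at most $2r/M$, because scales drop by a factor of at least $3$.

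If $r\ge r'$ and $\rho>0$, then $a_{j-1}$ lies on the rim by Lemma 3.7. So $\psi(a_{j-1})=4r/M$, and
$$\phi(a_0)\ge\phi(a_j)+2\rho/M.$$
If $r<r'$, then $r\le r'/2$, and
$$\phi(a_0)\ge\phi(a_j)-6r/M\ge\phi(a_j)-3r'/M.$$
In both cases the claim follows from (3.4) and (3.5). For $\rho=0$ it follows from (3.4) alone. ∎

### 3.4 Junctions and open lines

It remains to give each request a wire of length $O(\rho+1)$, with bounded overlap between nets. We first single out the squares in which wires will move sideways or pass from one module to another.

**Definition 3.9 (Junctions).** The *junctions* of a zone $Q$ of a module $\mathcal M$ are

- the blocks of $\mathcal M$ of side $\ell(Q)$ inside $5Q$, and
- the dyadic squares inside $Q$ that contain a cell of $\mathcal M_Q$.

A zone $Q$ has at most $50$ junctions. Each is clean, lies in $5Q$, and has side between $\ell(Q)/M$ and $\ell(Q)$. The blocks $A$ and $B$ of Lemma 3.7 are junctions.

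**Lemma 3.10 (Packing).** *The junctions contained in a dyadic square $R$ have total side length at most $2M\ell(R)$.*

*Proof.* We first show that, summing over the zones of all modules,
$$\sum_{Q\subseteq R}\ell(Q)\le4\ell(R).\tag{3.6}$$
The maximal zones contained in $R$ belong to a single module $\mathcal M$. It is the replacement of the smallest zone strictly containing $R$, or the root if there is no such zone.

If $R$ contains a zone of $\mathcal M$, then $R$ is a block of $\mathcal M$ or contains one of its cells. In the first case $R$ is clean, so these zones have total side at most $w(R)/\delta\le2\ell(R)$. In the second case (3.2) gives the same bound. Moreover, the zones of $\mathcal M_Q$ have total side at most $m_Q/100\le\ell(Q)/2$. Summing over generations proves (3.6).

Now consider a junction $J\subseteq R$ of a zone $Q$. If $\ell(Q)\le\ell(R)$, then $Q\subset5R$. By (3.6), such junctions have total side at most $50\cdot25\cdot4\,\ell(R)\le M\ell(R)$. If $\ell(Q)>\ell(R)$, then $\ell(J)>\ell(R)/M$. All dyadic subsquares of $R$ of such sizes together have total side at most $M\ell(R)$. ∎

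Call a line of a clean square $R$ *open in $R$* if it contains no fault and meets at most $K$ junctions contained in $R$. A junction $J$ meets $\ell(J)$ rows. So by Lemma 3.10 the number of rows of $R$ that are not open is at most
$$2\delta\ell(R)+2M\ell(R)/K\le\ell(R)/50.\tag{3.7}$$
The same holds for columns.

Say that $R$ is *left-anchored* if it is contained in a junction whose left side contains the left side of $R$. Define anchoring at the other three sides in the same way. A point $y\in R$ is *far* from a side of $R$ if its distance from that side is at least $\ell(R)/8$.

**Lemma 3.11 (Few squares use a given node).** *Let $y$ be a node. Among the clean squares $R$ that have an open line through $y$,*

1. *at most $K$ are junctions;*
2. *at most $12(K+1)$ are anchored at a side from which $y$ is far.*

*Proof.* All these squares contain $y$, so they are nested. The largest junction among them has an open line that meets all the others. This proves (1).

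For (2), by symmetry it suffices to bound the number of left-anchored squares $R_1\subsetneq\dots\subsetneq R_k$ of this kind by $3(K+1)$. The distance from $y$ to the left side of $R_i$ lies in $[\ell(R_i)/8,\ell(R_i))$. Hence at most three of the $R_i$ have their left sides in the same column of $\mathbb Z^2$.

For each such column, other than that of $R_k$, choose one $R_i$ and a junction $J\supseteq R_i$ whose left side lies in that column. The squares $J$ and $R_k$ are nested. If $R_i\subseteq R_k\subseteq J$, then the left side of $R_k$ would lie in the same column. So $J\subset R_k$.

These junctions are distinct and contain $y$, which lies on an open line of $R_k$. There are therefore at most $K$ of them, and $k\le3(K+1)$. ∎

### 3.5 Constructing the nets

**Routes.** Fix a request $(a_0,\nu)$ of size $\rho>0$. We describe a sequence of squares from the tile of $a_0$ to the block $A$ of Lemma 3.7. It alternates between two kinds of stages, for $i=0,\dots,j$.

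- *Ascent.* We are in a block of the module of $a_i$ that contains $a_i$. We pass to parents until we reach the cell of $a_i$ if $i<j$, or the block $A$ if $i=j$.
- *Transfer* (for $i<j$). The module of $a_i$ is the replacement of a zone $Z$. From the cell of $a_i$ we pass to parents until we reach $Z$. We then make at most two steps between adjacent blocks inside $3Z$ to reach the partner of that cell. This block contains $a_{i+1}$.

We do the same on the side of the supplier. Write $b_0=\operatorname{rep}(b)$ and $b_{i+1}=b_i^\uparrow$, ending with $b_{j'}=b$. The same rules give a sequence from the tile of $b_0$ to $B$. Joining the two sequences by the step between $A$ and $B$ gives the *route* of the request.

**Lemma 3.12 (Properties of routes).**

1. *All squares of a route are clean, and their side lengths sum to at most $12\rho$.*
2. *Consecutive squares are either parent and child, or adjacent junctions.*
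3. *Every square of the route that is not a junction is anchored at a side perpendicular to $\nu$.*
4. *The requests whose routes visit a given square $R$ have $O(\ell(R))$ distinct suppliers.*

*Proof.* Ascents visit blocks and transfers visit junctions, so all squares are clean. Along each half of the route the side lengths increase to $\rho$, and each value occurs at most three times. This gives (1). Claim (2) holds by construction.

For $i<j$ the site $a_i$ lies on the $\nu$-side of its cell, because $a_i\oplus\nu$ is undefined. The site $a_j$ lies on the $\nu$-side of $A$. Similarly, $b$ lies on the $(-\nu)$-side of $B$, and hence on that side of its zone, if it has one. By downward induction, each $b_i$ with $i<j'$ lies on the $(-\nu)$-side of its central cell. So every ascent ends in a junction, and the site that it follows lies on the corresponding side of this junction. The site then lies on the same side of every square of the ascent. This proves (3).

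For (4), let $R$ be a block of a module. Let $\mathcal S(R)$ consist of the copies $\operatorname{rep}(a)$ and $\operatorname{sup}(a,\nu')$, where $a$ is a site of that module on the boundary of $R$ and $\nu'$ is any direction for which the latter is defined. It has at most $20\ell(R)$ elements.

The supplier of our request equals $\operatorname{sup}(a_i,\nu)$ for every $i\le j$, and it equals $\operatorname{rep}(b_i)$ for every $i\le j'$. So it belongs to $\mathcal S(R)$ for every square $R$ visited during an ascent.

If instead $R$ is visited during a transfer, then $R$ is a junction of the zone $Z$ of that transfer. The supplier belongs to $\mathcal S(R')$ for a cell $R'$ of $\mathcal M_Z$, and $\ell(R')\le\ell(R)$. A given square is a junction of $O(1)$ zones, and each replacement has at most nine cells. This proves (4). ∎

**Assigning lines.** For each square $R$, and each supplier of a request whose route visits $R$, we choose the following open lines of $R$:

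- a *spine column* among the middle half of the columns of $R$, and a *spine row* among the middle half of its rows;
- for each child of $R$, a row and a column that meet this child.

For each pair of adjacent junctions, and each supplier of a request whose route steps between them, we also choose a *bridge*. This is a row or column that runs through both squares and is open in each.

By (3.7), every choice has at least $\ell(R)/4$ candidates. By Lemma 3.12(4), we can spread the choices so that each line of $R$ is assigned to $O(1)$ suppliers. Requests with the same supplier use the same lines.

**Wires.** Consider a request of size $\rho>0$ with $\nu$ horizontal. For vertical $\nu$, exchange rows and columns. Its *wire* is the union of the following pieces.

- **(a)** The spine column of every square of the route.
- **(b)** For each step between a square $R$ and its child $R'$, a segment of the row of $R$ chosen for $R'$. The segment runs between the spine columns of $R'$ and $R$.
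- **(c)** For each step between adjacent junctions, their bridge and their two spine rows.
- **(d)** At each end, the horizontal segment from the copy to the spine column of its tile.

The wire is connected and contains no fault. By Lemma 3.12(1), it has $O(\rho)$ nodes.

If $\rho=0$, the supplier is $a_0\oplus\nu$, and the wire is the straight segment between the two copies. It lies within their tiles, so it is fault-free and has at most $M$ nodes.

Let the net $\mathcal N(c)$ be the union of $c$ and the wires of all requests supplied by $c$.

**Lemma 3.13 (Bounded congestion).** *Every host node lies in $O(1)$ nets.*

*Proof.* Fix a node $y$. Charge each piece of type (a), (b) or (c) to the square in which its line was chosen, splitting a bridge between its two squares. For each square $R$, only $O(1)$ nets have a piece through $y$ charged to $R$. So it suffices to count the squares that are charged with some piece through $y$. Each of them has an open line through $y$.

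By Lemma 3.11(1), at most $K$ of them are junctions. Let $R$ be one of the others. Its piece has type (a) or (b), and by symmetry we may assume that the request is horizontal. By Lemma 3.12(3), $R$ is anchored at a vertical side. The spine columns of $R$ and of its children are far from both vertical sides of $R$, and hence so is $y$. By Lemma 3.11(2), there are at most $12(K+1)$ such squares.

Finally, suppose that a net contains $y$ as its own copy, on a piece of type (d), or on the wire of a request of size $0$. Then it is the net of a copy in the tile of $y$, or of a supplier of such a copy. There are at most $5M^2$ such nets. ∎

### 3.6 Proofs of upper bounds

*Proof of Proposition 3.3.* Use the copies and suppliers of Section 3.3 and the nets of Section 3.5. We have already checked (L1), and Lemma 3.13 gives (L2).

Let $C_1$ be an absolute integer such that the wire of a request of size $\rho$ has at most $C_1(\rho+1)$ nodes. Set $\theta:=C_1M\phi$, so that $|\theta|\le2C_1Mm$. If $c'$ supplies $c$ through a request of size $\rho$, then Lemma 3.8 gives
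$$C_1(\rho+1)\le\theta(c)-\theta(c')+8C_1M+C_1.$$
This is (L3), with an absolute constant. ∎

*Proof of Theorem 1.3.* We may assume $f\ge1$. Take the $F_i$ to be the single faults, and put
$$L:=\min\Big\{N,\ \frac{\delta N^2}{1600f}\Big\}.$$
If $L<8M$, then $N^2=O(1+f^2/N^2)$, and one live node can emulate the whole guest in the required time.

Otherwise let $s=4m\ge8M$ be the largest power of two with $s\le L$. The array contains at least $N^2/(4s^2)$ disjoint dyadic squares of side $s$. One of them, $P$, satisfies
$$w(P)\le\frac{4fs^2}{N^2}\le\frac{\delta s}{400}=\frac{\delta m}{100}.$$
Put $n=m/2$. By Proposition 3.3 and Lemma 3.2, the host emulates $T$ steps of $G_n$ in time $O(T+n)$.

Now let $k=\lceil N/n\rceil=O(1+f/N)$. Split $G_N$ into an $n\times n$ array of groups, some possibly empty, each of at most $k\times k$ nodes. The groups form a guest $G_n$. A step of a group consists of at most $k^2$ ordinary steps, and a message of a group consists of at most $k^2$ ordinary messages. Replacing each host step by $k^2$ host steps gives a static emulation of $G_N$ in time $O(k^2(T+n))$, as required. ∎

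Corollary 1.5 follows from Theorems 1.3 and 1.4.

*Proof of Theorem 1.6.* Let $c=\delta/6400$. If $N<8M$, then $cN<1$ and there are no faults. So assume $N\ge8M$.

A square of side $s'$ is covered by four dyadic squares of side less than $2s'$. After discarding nested ones, we obtain disjoint dyadic squares $F_i$ that cover the faults and have total side at most $8cN$.

Let $P$ be the largest dyadic square at the origin that fits in the array, and write $\ell(P)=4m$. Then $4m\ge8M$ and $N<8m$, so
$$w(P)\le8cN\le64cm=\delta m/100.$$
Proposition 3.3 and Lemma 3.2 apply. Grouping the guest nodes as in the previous proof, now with $k\le16$, completes the proof. ∎
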